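# Infinitely many closed Reeb orbits on unit cotangent bundles of non-aspherical manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold which is not aspherical and whose fundamental group contains an element of infinite order. We prove that every Reeb flow on the unit cotangent bundle of $M$ has infinitely many simple closed orbits. No nondegeneracy, convexity or symmetry is assumed. We find orbits of arbitrarily large period whose mean index is positive and bounded. Together with the recent solution of the closed geodesic problem for finite fundamental groups, this leaves the problem open only for aspherical manifolds and for infinite fundamental groups of finite exponent.

**Contents.** 1. Introduction. 2. Finiteness of the Floer complex. 3. Homology of the universal cover. 4. Homology of the twisted loop spaces. 5. Centralizers and conjugate powers.

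## 1. Introduction

***Motivation.*** The symplectic homology of a Liouville domain counts closed Reeb orbits together with all their iterates. To show that there are infinitely many *simple* orbits, one needs a feature of the homology which finitely many sequences of iterates cannot produce. The circle action is one source of such features. Viterbo [V] introduced the $S^1$-equivariant theory, and Bourgeois and Oancea [BO1] supplied its analytic foundations.

The model problem is whether every closed Riemannian manifold of dimension at least two has infinitely many closed geodesics. Equivariant methods have recently given a positive answer for spheres [OAI], and then for all manifolds with finite fundamental group [CDZ, Wa]. The case of an infinite fundamental group is recorded as open in [Wa, DX].

In this paper we treat infinite fundamental groups, for arbitrary Reeb flows. The group that acts on our Floer complex is the fundamental group, in place of the circle.

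***The setting.*** Let $M$ be a closed connected manifold of dimension $n$. We write $\pi=\pi_1(M)$ and denote the universal cover by $F$. The manifold is *aspherical* if $F$ is contractible.

Let $\alpha$ be a contact form for the standard contact structure on the unit cotangent bundle $S^*M$. Equivalently, we are given a fiberwise star-shaped hypersurface in $T^*M$. Closed orbits of the Reeb flow are allowed to be multiply covered. We denote by $T(x)$ the period of a closed orbit $x$, and by $\hat\mu(x)$ its mean Conley–Zehnder index with respect to the vertical distribution. For a closed geodesic, $\hat\mu$ is the mean Morse index.

**Theorem A.** *Assume that $M$ is not aspherical and that $\pi$ does not have finite exponent. Then every contact form on $S^*M$ has infinitely many simple closed Reeb orbits. More precisely, there exist a constant $C$ and closed orbits $x_1,x_2,\dots$ with*
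$$T(x_i)\to\infty,\qquad \tfrac12\le\hat\mu(x_i)\le C .$$

The second assertion implies the first. The ratio $\hat\mu/T$ is unchanged by iteration, and along the sequence $(x_i)$ it is positive and tends to zero.

We call $\alpha$ *index proper* if no such sequence exists. A form with finitely many simple closed orbits is index proper. Theorem A follows from the next statement.

**Theorem B.** *Assume that $M$ is not aspherical and that $S^*M$ carries an index proper contact form. Then:*

*(a) $H_*(F;k)$ is finite dimensional for every field $k$;*

*(b) $\pi$ has a subgroup of finite index which is a torsion group with finitely many conjugacy classes.*

*For (a), it is enough that no sequence as in Theorem A consists of contractible orbits.*

Neither hypothesis of Theorem A can be omitted. In negative curvature all mean indices vanish. Katok's Finsler metrics on spheres [Ka] have finitely many closed geodesics.

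***Closed geodesics.*** Finsler geodesic flows are Reeb flows. Combining Theorem A with [CDZ, Theorem A] or [Wa, Corollary B] gives the following.

**Corollary C.** *A closed Riemannian manifold of dimension at least two has infinitely many geometrically distinct closed geodesics, unless it is aspherical or its fundamental group is infinite and of finite exponent. A closed non-aspherical Finsler manifold has infinitely many, unless its fundamental group has finite exponent.*

We do not settle the closed geodesic problem in full. Our method gives no information on aspherical manifolds. We also do not know whether (a) and (b) can hold with $\pi$ infinite.

***Earlier work.*** Minimizing length gives infinitely many closed geodesics unless $\pi$ is covered by the conjugates of finitely many cyclic subgroups. The difficulty is that such groups are not classified. Bangert and Hingston [BH] treated $\pi=\mathbb Z$, using the action of $\pi$ on the higher homotopy groups. Taimanov [Ta] treated infinite solvable groups. Infinite residually finite groups are covered by [BH] and [BCEL], as explained in [DX]. Shelukhin and Zhang [SZ] gave criteria in terms of the action on higher homotopy groups, with applications to bumpy metrics.

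For Reeb flows, the Gromoll–Meyer criterion of unbounded Betti numbers [GM] was extended in [HM, McL]. Fernandes and Pering [FP] gave a criterion based on symplectically degenerate maxima. Local coefficients were used to produce closed orbits in [AFO, BDHO].

***Structure of the paper.*** In §2 we show that index properness makes the chain complex of the free loop space finitely generated over $\mathbb Z\pi$ in each degree above $n$. This is the only place where Floer theory is used. In §3 we prove part (a) of Theorem B as Theorem 3.1. In §4 we show that the twisted loop spaces of all elements in a subgroup of finite index have homology in one fixed degree above $n$. In §5 we prove part (b) as Theorem 5.1.

The orientation cover of $M$ inherits the hypothesis of Theorem B, and the conclusions descend from it. We therefore assume from now on that $M$ is oriented.

## 2. Finiteness of the Floer complex

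For $g\in\pi$ we define the *twisted loop space*
$$\Lambda_gF=\{c:[0,1]\to F\ :\ c(1)=g\,c(0)\},$$
and we write $\Lambda F$ when $g=1$. The disjoint union of these spaces is a $\pi$-covering of the free loop space $\Lambda M$. It is the pull-back of $F\to M$ by evaluation at $0$.

The component of $\Lambda M$ given by the conjugacy class of $g$ is $\Lambda_gF/Z(g)$, where $Z(g)$ is the centralizer. A $\pi$-module $N$ defines a local system on $\Lambda M$, which we also denote by $N$.

**Definition 2.1.** A union $Y$ of components of $\Lambda M$ is *finite above $n$* if the chain complex of its $\pi$-covering is homotopy equivalent, component by component, to a complex $P$ of free $\mathbb Z\pi$-modules such that $P_j$ is finitely generated for every $j>n$.

**Proposition 2.2.** *If $\alpha$ is index proper, then $\Lambda M$ is finite above $n$. If the condition holds only for contractible orbits, then the component of contractible loops is finite above $n$.*

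The proof uses three standard facts. For $a>0$ not a period, let $CF^{a}$ be the Floer complex of a Hamiltonian of slope $a$ on the domain bounded by our hypersurface. We take coefficients in $\mathbb Z\pi$, twisted by the usual rank one local system determined by $w_2(M)$. This is a finite complex of free $\mathbb Z\pi$-modules, and it splits according to free homotopy classes.

1. *Viterbo's theorem with local coefficients.* The homotopy colimit of the $CF^a$ is quasi-isomorphic over $\mathbb Z\pi$ to the chain complex of the $\pi$-covering of $\Lambda M$. The quasi-isomorphism preserves degrees and free homotopy classes. See [AS, Ab], and [AFO, BDHO] for general coefficients.

2. *Action windows* [V, BO2]. For small $a$, the complex $CF^a$ is homotopy equivalent to one concentrated in degrees $0,\dots,n$. Let $a<b$ be non-periods, and let $\alpha'$ be a nondegenerate form sufficiently $C^\infty$-close to $\alpha$. The cone of $CF^a\to CF^b$ is homotopy equivalent to a free complex with two generators for each closed orbit $y$ of $\alpha'$ with period in $(a,b)$. Their degrees are $\mu(y)$ and $\mu(y)+1$, where $\mu$ is the Conley–Zehnder index.

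3. *The mean index* [SaZ]. It depends continuously on the linearized flow, and $|\mu(y)-\hat\mu(y)|\le n-1$.

*Proof of Proposition 2.2.* Choose non-periods $a_0<a_1<\dots$ tending to infinity, with $a_0$ small. For each $i\ge1$, choose a nondegenerate perturbation as in fact 2 for the window $(a_{i-1},a_i)$. By compactness we can take it so small that each of its orbits $y$ in the window is close to an orbit $x$ of $\alpha$ in the window. We can also arrange that $x$ is homotopic to $y$ and that $|\hat\mu(x)-\hat\mu(y)|<\frac12$.

If $y$ gives a generator of degree $j>n$, then $j-n\le\hat\mu(y)\le j+n-1$. Hence
$$\tfrac12\le \hat\mu(x)\le j+n .$$
By index properness, only finitely many windows contribute generators of degree $j$.

The mapping telescope of the $CF^{a_i}$ is filtered, and its successive quotients are the cones in fact 2. Replacing each cone by its free model gives a complex $P$ as in Definition 2.1. The quasi-isomorphism of fact 1 is a homotopy equivalence, because both complexes are built by successively attaching free cells. The same argument applies to the contractible orbits alone. ∎

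**Lemma 2.3.** *Let $Y$ be finite above $n$, let $j>n$, and let $k$ be a field.*

*(i) For every $k$-vector space $V$, the map $H^j(Y;k\pi)\otimes V\to H^j(Y;k\pi\otimes V)$ is bijective.*

*(ii) Only finitely many components of $Y$ have nonzero $H_j(\,\cdot\,;k\pi)$.*

*(iii) Let $R$ be a Noetherian commutative ring, and $N$ an $R\pi$-module which is finitely generated over $R$. Then $H_j(Y;N)$ is finitely generated over $R$.*

*Proof.* A cocycle $P_j\to k\pi\otimes V$ takes values in $k\pi\otimes V'$ for some finite dimensional $V'\subset V$. This gives surjectivity in (i), and injectivity follows by applying linear forms on $V$. Statements (ii) and (iii) follow directly from the finite generation of $P_j$. ∎

## 3. Homology of the universal cover

In this section we prove part (a) of Theorem B. We denote by $X=\Lambda F/\pi$ the component of contractible loops in $\Lambda M$. Evaluation is a fibration $X\to M$. Its fiber is the based loop space $\Omega=\Omega F$, and the constant loops form a section.

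**Theorem 3.1.** *If $X$ is finite above $n$, then $H_*(F;k)$ is finite dimensional for every field $k$.*

We argue by contradiction. Let $m\ge2$ be the least degree in which $N:=H_m(F;k)$ is infinite dimensional, and put $e=m-1\ge1$.

Pull back the tautological class in $H^m(F;N)$ by the evaluation $S^1\times\Lambda F\to F$, and integrate over $S^1$. This gives a class
$$\tau\in H^e(\Lambda F;N).$$
Its restriction to $\Omega$ is, up to sign, the homology suspension $\sigma:H_e(\Omega;k)\to N$. We need two properties of this restriction.

First, $\tau$ is additive under concatenation: its pull-back to $\Omega\times\Omega$ is $\tau\times1+1\times\tau$.

Second, $\sigma$ has infinite rank. Indeed, the Serre spectral sequence of the path fibration shows that $H_i(\Omega;k)$ is finite dimensional for $i<e$. The differentials $d^r$ with $r<m$ which leave $E^2_{m,0}=N$ therefore have finite dimensional targets. So the transgressive classes, which form the image of $\sigma$, have finite codimension in $N$.

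We work in the derived $\infty$-category of local systems of $k$-complexes, where a class in $H^e(\,\cdot\,;V)$ is a morphism $k\to V[e]$. For a finite dimensional subspace $U\subset N$, let $\mathcal G_U$ be the fiber of $\tau$ modulo $U$. This is an object on $\Lambda F$ which depends functorially on $U$, and there is an exact triangle
$$(N/U)[e-1]\to\mathcal G_U\to k\xrightarrow{\ \tau\ }(N/U)[e]. \tag{3.1}$$
Applying $\mathcal G_U\to k$ to the last factor gives maps $\mathcal G_U^{\otimes(s+1)}\to\mathcal G_U^{\otimes s}$.

For an object $\mathcal E$ on $\Lambda F$, let $\mathcal E_!$ be its direct image on $X$ with finite supports. The stalk of $\mathcal E_!$ is the direct sum of the stalks of $\mathcal E$ over the sheets of the covering. For a constant system $V$ we have $V_!=k\pi\otimes V$.

**Remark 3.2 (Structure of the proof).** Finiteness above $n$ allows any class of degree $n$ to be lifted to $\mathcal G_U^{\otimes r}$ once $U$ is large (Lemma 3.3). On the other hand, $\sigma$ has infinite rank, so there are always based loops on which $\tau$ is nonzero modulo $U$. This prevents lifting on each fiber of $X\to M$ (Lemma 3.4), and hence on $X$. The last step is a form of the ghost lemma [Ch]. The strategy is related to the theorem of [FKLZ] on stabilizers of oligomorphic actions.

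*Proof of Theorem 3.1.* Fix $U$, and choose a countable simplicial model of $\Omega$ with an exhaustion by finite subcomplexes $L$. The covering $\Lambda F\to X$ is trivial over $\Omega$. On the sheet indexed by $g$, the system $\mathcal G_U$ is isomorphic to $\mathcal G_{g^{-1}U}$ on the base sheet. Since $L$ is finite,
$$H^*\big(L;(\mathcal G_U^{\otimes s})_!\big)=\bigoplus_{g\in\pi}H^*\big(L;\mathcal G_{g^{-1}U}^{\otimes s}\big).$$

By Lemma 3.4 below, the map of towers
$$\big\{H^*(L;(\mathcal G_U^{\otimes(s+1)})_!)\big\}_L\to\big\{H^*(L;(\mathcal G_U^{\otimes s})_!)\big\}_L$$
is pro-zero. It therefore induces zero on both $\lim$ and $\lim^1$. By the Milnor exact sequence, the composite of two consecutive maps,
$$H^*\big(\Omega;(\mathcal G_U^{\otimes(s+2)})_!\big)\to H^*\big(\Omega;(\mathcal G_U^{\otimes s})_!\big),$$
is zero.

Thus $\mathcal G_U^{\otimes(s+2)}\to\mathcal G_U^{\otimes s}$ induces zero on the second page of the Serre spectral sequence of $X\to M$. It therefore raises the Serre filtration by one. Only the columns $0,\dots,n$ are nonzero, so that
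$$H^*\big(X;(\mathcal G_U^{\otimes(2n+2)})_!\big)\to H^*(X;k\pi)$$
is zero for every $U$.

By Lemma 3.3 we obtain $H^n(X;k\pi)=0$. But $M$ is a retract of $X$, and $H^n(M;k\pi)=H^n_c(F;k)=k$. This is a contradiction. ∎

**Lemma 3.3.** *Let $\xi\in H^n(X;k\pi)$ and $r\ge1$. There is a finite dimensional $U\subset N$ such that $\xi$ lifts to $H^n(X;(\mathcal G_U^{\otimes r})_!)$.*

*Proof.* Let $\mathcal J_U$ be the fiber of $\mathcal G_U^{\otimes r}\to k$. The obstruction to lifting $\xi$ lies in $H^{n+1}(X;(\mathcal J_U)_!)$ and is natural in $U$.

By (3.1), the object $\mathcal J_U$ has a natural finite filtration. Its quotients are finite sums of the constant systems $(N/U)^{\otimes i}[i(e-1)]$ with $1\le i\le r$. The corresponding cohomology groups are
$$H^{\,n+1+i(e-1)}\big(X;k\pi\otimes(N/U)^{\otimes i}\big),$$
and all of them lie in degrees above $n$.

By Lemma 2.3(i), an element of such a group involves only finitely many vectors of $N/U$. It therefore vanishes after $U$ is enlarged. Each enlargement pushes the obstruction one step down the filtration, so it vanishes after finitely many enlargements. ∎

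**Lemma 3.4.** *Let $L\subset\Omega$ be a finite subcomplex and let $s,d\ge0$. There is a finite subcomplex $L'\supset L$ such that, for every subspace $U\subset N$ of dimension $d$, the map*
$$H^*\big(L';\mathcal G_U^{\otimes(s+1)}\big)\to H^*\big(L;\mathcal G_U^{\otimes s}\big)$$
*is zero.*

*Proof.* *Step 1. We construct $L'$.*

Let $N_L\subset N$ be the image of $H_e(L;k)$ under $\sigma$, and put $R=d+\dim N_L+s+1$.

The simplicial $e$-cycles of minimal support span the space of all $e$-cycles. The support $T$ of such a cycle is a finite connected complex of dimension $e$, with $H_e(T;k)=k$. Since $\sigma$ has infinite rank, there are such complexes $T_1,\dots,T_R$ whose classes have linearly independent images $v_1,\dots,v_R\in N$.

Choose points $t_i\in T_i$, and let $c_i:L\times T_i\to\Omega$ be concatenation. Since $\Omega$ is connected, the restriction of $c_i$ to $L\times\{t_i\}$ is homotopic to the inclusion of $L$. Let $L'$ contain the images of all the maps $c_i$ and of these homotopies. By additivity,
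$$c_i^*\tau=\tau|_L\times1+(1\times\beta_i)\otimes v_i, \tag{3.2}$$
where $\beta_i$ is a generator of $H^e(T_i;k)$.

Now fix $U$. After renumbering, we may assume that $v_1,\dots,v_{s+1}$ are linearly independent modulo $U+N_L$. Let $\eta\in H^*(L';\mathcal G_U^{\otimes s})$ be a class which lifts to $\mathcal G_U^{\otimes(s+1)}$. We must show that $\eta|_L=0$.

*Step 2. For $i\le s+1$, the map $q_i:\mathcal G_U^{\otimes s}\to\mathcal G_{U+kv_i}^{\otimes s}$ annihilates $\eta|_L$.*

Choose a linear form $\ell$ on $N$ which vanishes on $U+N_L$ and satisfies $\ell(v_i)=1$. Since $\eta$ lifts, (3.1) gives $\ell(\tau)\cup\eta=0$. By (3.2) we have $c_i^*\ell(\tau)=1\times\beta_i$. Hence
$$(1\times\beta_i)\cup c_i^*(q_i\eta)=0 .$$

Again by (3.2), the system $c_i^*\mathcal G_{U+kv_i}$ is pulled back from $L$. The Künneth formula therefore applies. Multiplication by $\beta_i$ is injective on $H^0(T_i;k)$ and zero in positive degrees. So the $H^0(T_i;k)$-component of $c_i^*(q_i\eta)$ vanishes. This component is the restriction to $L\times\{t_i\}$, so $q_i(\eta|_L)=0$.

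*Step 3. We prove the lemma.*

Write $N/U=N_1\oplus N_2$, where $N_1$ is the image of $N_L$ and $N_2$ contains the images of $v_1,\dots,v_{s+1}$. On $L$ the class $\tau$ takes values in $N_1$. Hence
$$\mathcal G_U|_L\cong\mathcal G'\oplus N_2[e-1],$$
where $\mathcal G'$ is the fiber of $k\to N_1[e]$.

Since $L$ is finite, $H^*(L;\mathcal G_U^{\otimes s})$ is a direct sum of spaces of the form $H\otimes N_2^{\otimes j}$ with $j\le s$. On each of them, $q_i$ acts through the projection $N_2\to N_2/kv_i$ in every factor.

Expand $\eta|_L$ in a basis of $N_2$ which contains $v_1,\dots,v_{s+1}$. Each monomial has at most $s$ factors, so it omits some $v_i$. Its coefficient is then preserved by $q_i$, and it vanishes by Step 2. ∎

## 4. Homology of the twisted loop spaces

In this section we assume that $M$ is not aspherical and that $X$ is finite above $n$. By Theorem 3.1, the homology of $F$ is finite dimensional over every field. We do not assume that it is finitely generated over $\mathbb Z$, nor that $\pi$ has finite cohomological dimension.

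**Proposition 4.1.** *There exist a prime $p$, an integer $j>n$ and a normal subgroup $\pi'\subset\pi$ of finite index with the following property. For every $g\in\pi'$, the homology $H_*(\Lambda_gF;\mathbb F_p)$ is finite dimensional in each degree and nonzero in degree $j$.*

*Proof.* By Lemma 4.2 below, there is a prime $p$ with $\widetilde H_*(F;\mathbb F_p)\ne0$. By Lemma 4.4, there is $j>n$ with $H_j(\Lambda F;\mathbb F_p)\neq0$. The homology of $\Lambda F$ is finite dimensional in each degree, by the Serre spectral sequence. It remains to compare $\Lambda_gF$ with $\Lambda F$.

Let $A=C_*(\Omega F;\mathbb F_p)$ be the Pontryagin algebra. Since $F$ is simply connected, free and based homotopy classes of self-maps of $F$ agree. So each $g\in\pi$ defines a homotopy class of endomorphisms of $A$, compatibly with composition.

The space $\Lambda_gF$ is the Borel construction for the $g$-twisted conjugation action of $\Omega F$ on itself. As in the untwisted case [Go], its homology is the Hochschild homology $HH_*(A;A_g)$, where the bimodule $A_g$ is $A$ with one action twisted by $g$. This depends only on the homotopy class of the endomorphism.

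The algebra $A$ has a minimal free model $(TV,d)$, where $V$ is the desuspension of $\widetilde H_*(F;\mathbb F_p)$ [AH, HL]. The space $V$ is finite dimensional and lies in positive degrees. Each graded piece of $TV$ is therefore a finite set, and $(TV,d)$ has only finitely many endomorphisms.

The elements of $\pi$ which act homotopically to the identity thus form a normal subgroup $\pi'$ of finite index. For $g\in\pi'$ we have $H_*(\Lambda_gF;\mathbb F_p)\cong H_*(\Lambda F;\mathbb F_p)$. ∎

**Lemma 4.2.** *There is a prime $p$ with $\widetilde H_*(F;\mathbb F_p)\ne0$.*

*Proof.* Assume not. Since $F$ is simply connected and not contractible, $\widetilde H_*(F;\mathbb Q)$ is then nonzero, and it is finite dimensional. In particular $F$ has a nonzero rational homotopy group of odd degree, since otherwise its rational cohomology would be a polynomial algebra.

Hence $\mathfrak g=\pi_*(\Omega)\otimes\mathbb Q$ is nonzero in some even degree. All its graded symmetric powers are therefore nonzero.

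*Step 1. There exist $j>n$ and a finite dimensional $\mathbb Q\pi$-module $W$ with $H_j(X;W)\ne0$.*

Double iteration of loops is a fiber-preserving self-map of $X\to M$ which covers the identity. By the Milnor–Moore theorem [MM], $H_*(\Omega;\mathbb Q)$ is the enveloping algebra of $\mathfrak g$. Double iteration acts on it diagonalizably, and the eigenspace for $2^r$ is isomorphic to $\mathrm{Sym}^r\mathfrak g$.

Take $r=n+1$. Let $j\ge r$ be the lowest degree in which this eigenspace is nonzero, and let $E$ be its part of degree $j$. This is a finite dimensional $\mathbb Q\pi$-module. Put $W=E^\vee$.

The homological Serre spectral sequence of $X\to M$ with coefficients in $W$ splits into eigenspaces. In the summand for $2^r$, all rows below $j$ vanish. Its corner term $H_0(M;E\otimes E^\vee)$ is nonzero, as the trace shows, and it survives. This proves Step 1.

*Step 2. We derive a contradiction.*

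The group $\pi$ is finitely generated, so it preserves a $\mathbb Z[1/\ell]$-lattice $W_0\subset W$ for some integer $\ell$. By Lemma 2.3(iii) and Step 1, the module $H_j(X;W_0)$ is finitely generated and has positive rank. Hence $H_j(X;W_0/p)\ne0$ for every prime $p$ not dividing $\ell$.

However, $\Omega$ is $\mathbb F_p$-acyclic because $F$ is. Thus $H_j(X;W_0/p)=H_j(M;W_0/p)$, and this vanishes since $j>n$. ∎

The next lemma is also used in §5.

**Lemma 4.3.** *Let $R=\mathbb Z/p^r$, let $G$ be a group, and let $K$ be a nonnegatively graded complex of free $RG$-modules. Assume that $K$ is homotopy equivalent over $R$ to a complex $K_0$ which is free and finitely generated in each degree. Then, naturally in the free $R$-module $V$,*
$$\mathrm{Hom}_{RG}(K,RG\otimes V)\simeq K_0^\vee\otimes_R\mathrm{RHom}_{RG}(R,RG\otimes V).$$

*Proof.* The left hand side is $\mathrm{RHom}_{RG}(R,\mathrm{Hom}_R(K,RG\otimes V))$. By the hypothesis on $K$, the equivariant map
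$$K^\vee\otimes RG\otimes V\to\mathrm{Hom}_R(K,RG\otimes V)$$
is a quasi-isomorphism.

The substitution $\varphi\otimes g\mapsto g^{-1}\varphi\otimes g$ turns the diagonal action on $K^\vee\otimes RG$ into the action on the second factor alone. We may then replace $K^\vee$ by $K_0^\vee$. This factor can be moved outside $\mathrm{RHom}$, because only finitely many of its terms contribute in each degree. ∎

**Lemma 4.4.** *If $\widetilde H_*(F;\mathbb F_p)\ne0$, then $H_j(\Lambda F;\mathbb F_p)\ne0$ for infinitely many $j$.*

*Proof.* Let $f>0$ be the top degree of $H_*(F;\mathbb F_p)$, and let $B=C^*(F;\mathbb Z_p)$. The complex $B$ is $p$-complete and has finite dimensional cohomology modulo $p$. It is therefore equivalent to a finite complex of finitely generated free $\mathbb Z_p$-modules.

*Step 1. The module $H^f(B)$ has positive rank.*

We adapt the duality argument for fibrations in [Got]. Let $R=\mathbb Z/p^r$, and let $K$ be the cellular chain complex of $F$ over $R$. Over $R$, it is homotopy equivalent to a finite free complex $K_0$. Put $D=\mathrm{RHom}_{R\pi}(R,R\pi)$. Poincaré duality for $M$ and Lemma 4.3 give
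$$K_0^\vee\otimes_RD\simeq K_0[-n].$$

Since $F$ is connected, $R$ is a direct summand of $K_0^\vee$ in degree $0$. So $D$ is a summand of a perfect complex, and is itself perfect. Comparing total dimensions of homology modulo $p$, we see that $D$ is a shift of $R$.

Consequently $K_0$ is a shift of $K_0^\vee$, and the shift exchanges the degrees $0$ and $f$. Thus $B/p^r$ has a summand $R$ in degree $f$. This holds for every $r$, which proves Step 1.

*Step 2. We prove the lemma.*

The Hochschild complex of $B$ has finitely generated cohomology in each degree, because $F$ is simply connected. Its reduction modulo $p$ computes $H^*(\Lambda F;\mathbb F_p)$ [Jo]. By the universal coefficient theorem, it is enough to show that the Hochschild homology of $B\otimes\mathbb Q$ is nonzero in infinitely many degrees.

Now $B\otimes\mathbb Q$ is an $E_\infty$-algebra over $\mathbb Q_p$, so it has a simply connected minimal Sullivan model. Its reduced cohomology is finite dimensional, and nonzero by Step 1. The model therefore has a generator of odd degree.

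Let $y$ be such a generator of lowest degree, and let $x_1,\dots,x_l$ be the generators of smaller degree, which are all even. In the free loop model of Vigué-Poirrier and Sullivan [VS], which computes the Hochschild homology, the elements $\bar x_1\cdots\bar x_l\,\bar y^{\,s}$ for $s\ge1$ are cocycles. They are not exact, since all differentials lie in the ideal generated by the unbarred generators. ∎

## 5. Centralizers and conjugate powers

In this section we prove part (b) of Theorem B. We assume that $M$ is not aspherical and that $\Lambda M$ is finite above $n$. We fix $p$, $j$ and $\pi'$ as in Proposition 4.1, and put $k=\mathbb F_p$.

**Theorem 5.1.** *The group $\pi'$ is a torsion group with finitely many conjugacy classes.*

*Proof.* *Step 1. There are finitely many conjugacy classes.*

Let $g\in\pi'$. The homology with coefficients in $k\pi$ of the corresponding component of $\Lambda M$ is a direct sum of copies of $H_*(\Lambda_gF;k)$. It is therefore nonzero in degree $j$. By Lemma 2.3(ii), the group $\pi'$ is a finite union of conjugacy classes of $\pi$. Each of these splits into finitely many conjugacy classes of $\pi'$.

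*Step 2. If $\pi'$ is not a torsion group, it contains an element $h$ of infinite order which is conjugate in $\pi$ to $h^{a_1},\dots,h^{a_{n+1}}$, where the $a_i>1$ are powers of distinct primes.*

Arguments of this kind are familiar from work on the Bass conjecture [Li]. Let $g\in\pi'$ have infinite order. By Step 1, its positive powers lie in a finite set of conjugacy classes of $\pi$. For each prime $q$, taking $q$-th powers defines a self-map of this set.

Infinitely many primes define the same map $\phi$, and some iterate $\phi^o$ is idempotent. Choose a positive power $h$ of $g$ whose class lies in the image of $\phi^o$. Then $h$ is conjugate to $h^{q^o}$ for each of these primes $q$.

*Step 3. No such element $h$ exists.*

Let $S$ be the multiplicative monoid generated by $a_1,\dots,a_{n+1}$. Then $h$ is conjugate to $h^a$ for every $a\in S$. Consider the group
$$\Gamma=\{\gamma\in\pi\ :\ \gamma h^a\gamma^{-1}=h^b\text{ for some }a,b\in S\}.$$
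Since $h$ has infinite order, the rule $\gamma\mapsto b/a$ is a well-defined homomorphism. Its image is the subgroup of $\mathbb Q^\times$ generated by $S$, which is isomorphic to $\mathbb Z^{n+1}$. Its kernel is the directed union
$$Z_\infty=\bigcup_{a\in S}Z(h^a).$$

All the groups $Z(h^a)$ are conjugate to $Z(h)$. By Lemma 5.2 below, the spaces $H_*(F/Z(h^a);k)$ have the same finite dimension. Their direct limit $H_*(F/Z_\infty;k)$ is therefore finite dimensional. Let $t\ge0$ be its top degree.

The group $\Gamma/Z_\infty\cong\mathbb Z^{n+1}$ acts freely on $F/Z_\infty$. Since $k$ is finite, a subgroup $\Delta$ of finite index acts trivially on homology. In the Cartan–Leray spectral sequence of this action, the corner term
$$H_{n+1}\big(\Delta;H_t(F/Z_\infty;k)\big)\cong H_t(F/Z_\infty;k)$$
is nonzero and survives. Thus the $n$-dimensional manifold $(F/Z_\infty)/\Delta$ has nonzero homology in degree $n+1+t$. This is impossible. ∎

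**Lemma 5.2.** *For every $g\in\pi'$, the space $H_*(F/Z(g);k)$ is finite dimensional.*

*Proof.* Write $G=Z(g)$, and let $V$ be a $k$-vector space. The $G$-module $kG$ is a direct summand of $k\pi$. By Lemma 2.3(i), the map
$$H^i(\Lambda_gF/G;kG)\otimes V\to H^i(\Lambda_gF/G;kG\otimes V)$$
is therefore bijective for $i>n$.

By Lemma 4.3, this map is the tensor product of the identity of $H^*(\Lambda_gF;k)$ with
$$H^*(G;kG)\otimes V\to H^*(G;kG\otimes V). \tag{5.1}$$
Since $H^j(\Lambda_gF;k)\ne0$ and $j>n$, the map (5.1) is bijective in every degree.

Let $Q$ be the cellular chain complex of $F$ over $k$. It is a bounded complex of countably generated free $kG$-modules, and its homology is finite dimensional by Theorem 3.1. Lemma 4.3 and (5.1) show that $\mathrm{Hom}_{kG}(Q,\cdot\,)$ commutes, up to quasi-isomorphism, with direct sums of free modules. By induction on the length, it commutes with direct sums of complexes of free modules concentrated in degrees $0,\dots,n$.

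We conclude as in Strebel's finiteness criterion [St]. Write $Q$ as an increasing union of subcomplexes $Q_1\subset Q_2\subset\cdots$, each generated by finitely many orbits of cells. There is a degreewise split exact sequence
$$0\to\bigoplus_iQ_i\to\bigoplus_iQ_i\to Q\to0 .$$
Applying $\mathrm{Hom}_{kG}(Q,\cdot\,)$ shows that $[Q,Q]=\varinjlim\,[Q,Q_i]$, where brackets denote homotopy classes of chain maps. So the identity of $Q$ factors up to homotopy through some $Q_i$.

Hence $H_*(F/G;k)=H_*(k\otimes_{kG}Q)$ is a retract of $H_*(k\otimes_{kG}Q_i)$, which is finite dimensional. ∎

*Proof of Theorems A and B.* Part (a) of Theorem B, including the statement on contractible orbits, follows from Proposition 2.2 and Theorem 3.1. Part (b) follows from Proposition 2.2 and Theorem 5.1.

A torsion group with finitely many conjugacy classes has finite exponent, and so does any group containing it with finite index. Under the hypotheses of Theorem A, no contact form on $S^*M$ can therefore be index proper. ∎
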